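\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newcommand\RR{\mathbb{R}}
\newcommand\del{\partial}
\newcommand\eps{\epsilon}
\newcommand\KK{\mathcal{K}}
\newcommand\EE{\mathcal{E}}
\newcommand\MM{\mathcal{M}}
\newcommand\NN{\mathcal{N}}
\newcommand\TT{\mathcal{T}}
\newcommand\WW{\mathcal{W}}
\newcommand\brho{\bar\rho}
\newcommand\sgn{\operatorname{sgn}}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\numberwithin{equation}{section}

\begin{document}
\title[Stable non-uniqueness for isothermal fluids]
{Stable non-uniqueness of entropy solutions\\
to the isothermal gas dynamics equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\textit{AMS Subject Classification:} 35L65, 35A02, 35L67, 76N15.
\newline
\textit{Key Words:} Euler equations, isothermal gas, entropy solution,
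non-uniqueness, parametric resonance, relative entropy.}

\begin{abstract}
We prove that bounded entropy solutions of the one-dimensional isothermal Euler
equations are not determined by their initial data, and that this failure persists
under arbitrary small measurable perturbations. There is an open ball in $L^\infty$,
consisting of data bounded away from the vacuum, every point of which generates a
continuum of solutions. These solutions dissipate all convex weak entropies and are
strong limits of Nishida's solutions of bounded variation. In particular, the BV
semigroup has no continuous extension to any point of the ball.

The center of the ball describes the collision of two fast streams, slightly modulated
on all scales. Sound waves trapped between the two resulting shocks are amplified by
parametric resonance. To carry this instability over to rough solutions, we prove
relative entropy estimates which do not involve the total variation and hold up to the
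vacuum. They rest on weights adapted to the two characteristic families and on the
positivity of a determinant formed from two exponential entropies.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the one-dimensional motion of an isothermal gas with unit sound
speed,
\begin{equation}\label{euler}
\begin{split}
&\del_t\rho+\del_x(\rho u)=0,\\
&\del_t(\rho u)+\del_x(\rho u^2+\rho)=0,
\end{split}
\end{equation}
the unknowns being the density $\rho\ge0$ and the velocity $u$.

For data of bounded variation away from the vacuum, the Cauchy problem is well posed
with no restriction on size. Nishida \cite{Nishida} constructed global solutions, and
Colombo and Risebro \cite{CR} obtained a Lipschitz semigroup. For data that are merely
bounded, with vacuum allowed, global entropy solutions were constructed by Huang and
Wang \cite{HW} and by LeFloch and Shelukhin \cite{LS}. As in DiPerna's theory of
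isentropic gases \cite{DiPerna2}, these solutions are obtained by compactness along a
subsequence. One would like to know whether they are unique, if not for all data then
at least for generic data. Bressan \cite[Open Problems 5 and 6]{Bressan} asks, for
general systems, how far the semigroup extends into $L^\infty$ and whether bounded data
can have several admissible solutions.

We show that uniqueness fails on a nonempty \emph{open} subset of $L^\infty$. The
solutions we construct are strong limits of trajectories of the BV semigroup. Hence
uniqueness cannot be restored by a uniformly small perturbation of the data. Nor can it
be restored by any admissibility condition that holds for BV solutions and is preserved
under bounded, almost everywhere convergence.

\section{Main result}

Let $m:=\rho u$. For $K>0$, the states with $\rho e^{\pm u}\le K$, together with the
vacuum, form the compact convex set
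$$
\KK_K:=\bigl\{(\rho,m):\ 0\le\rho\le K,\quad |m|\le\rho\ln(K/\rho)\bigr\}.
$$
All data and solutions in this paper take values in some $\KK_K$. By a {\sl convex weak
entropy pair} we mean an entropy pair $(\eta,q)$ which is of class $C^2$ for $\rho>0$,
is continuous on $\KK_K$ and vanishes at the vacuum, with $\eta$ convex in $(\rho,m)$.
An {\sl entropy solution} with data $(\rho_0,m_0)$ is a measurable function
$(\rho,m)$ such that
\begin{equation}\label{entropy}
\iint_{t>0}\bigl(\eta(\rho,m)\,\del_t\varphi+q(\rho,m)\,\del_x\varphi\bigr)\,dxdt
+\int_\RR\eta(\rho_0,m_0)\,\varphi|_{t=0}\,dx\ge0
\end{equation}
for all such pairs and all test functions $\varphi\ge0$. The choices
$\eta=\pm\rho,\pm m$ give \eqref{euler}. The mechanical energy is also included.

In the mass coordinate $y$, with $v:=1/\rho$, the system becomes
\begin{equation}\label{lagr}
\del_tU+\del_yF(U)=0,\qquad U=(v,u),\qquad F(U)=(-u,1/v).
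\end{equation}
Its speeds are $\pm\rho$ and its Riemann invariants are $u\pm\ln\rho$. Away from the
vacuum, \eqref{euler} and \eqref{lagr} have the same weak solutions and the same entropy
inequalities \cite{Wagner}. We use the following two known results.

\medskip\noindent
(A) (\cite{Nishida,CR}) {\it Fix a state $U_\infty$ and a number $N>0$. Every $U_0$ with
$U_0-U_\infty\in L^1$ and $TV(\ln v_0)+TV(u_0)\le N$ generates a global weak solution of
\eqref{lagr} which has uniformly bounded variation, stays in a compact subset of
$\{v>0\}$, and whose jumps are Lax shocks. The map $(t,U_0)\mapsto U(t)$ is Lipschitz
continuous for the $L^1$ distance.}

\medskip\noindent
(B) (\cite{HW}, \cite[Theorem 2.4]{LS}) {\it Every sequence of entropy solutions with
values in a fixed set $\KK_K$ has a subsequence that converges almost everywhere.}

\medskip
We call the solutions in (A), in either system of coordinates, {\sl BV solutions}. They
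are entropy solutions, since Lax shocks dissipate every convex entropy. They also leave
each $\KK_K$ invariant. To see this, integrate the inequalities for the convex entropies
$\rho^b\exp(\pm\sqrt{b^2+b}\,u)$ of \eqref{lagr} over a cone of dependence, take $b$-th
roots, and let $b\to\infty$.

We say that $(\rho,m)$ is a {\sl limit solution} with data $(\rho_0,m_0)$ if it is the
almost everywhere limit of BV solutions, with values in a fixed $\KK_K$, whose data tend
to $(\rho_0,m_0)$ in $L^1_{loc}$. By dominated convergence, limit solutions satisfy
\eqref{entropy}.

\begin{theorem}\label{T1} {\rm (Non-uniqueness on an open set of data.)}
There is a nonempty open ball in $L^\infty(\RR)^2$, consisting of data $(\rho_0,m_0)$
bounded away from the vacuum, with the following property. For every datum in the ball
and every $T>0$, there is a continuum of limit solutions of \eqref{euler} with this
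datum which are pairwise distinct on the strip $0<t<T$.
\end{theorem}

We deduce this from a more precise statement. It shows that only the behavior of the data
near one point matters, and only in the mean. The data may therefore contain vacuum, even
arbitrarily close to that point.

\begin{theorem}\label{T2} {\rm (A local criterion for non-uniqueness.)}
For every $\eps_0>0$ there are constants $\rho_\flat,M>0$, $\lambda>1$, and functions
$\rho_*,u_*\in C^1(\RR\setminus\{0\})$, invariant under $x\mapsto\lambda x$ and satisfying
$$
|\ln(\rho_*/\rho_\flat)|+|u_*+M\sgn x|\le\eps_0,
$$
for which the following holds. For each $K>0$ there is $\delta_K>0$ such that the
conclusion of Theorem~\ref{T1} is valid for every measurable
$(\rho_0,m_0):\RR\to\KK_K$ with
\begin{equation}\label{hyp}
\limsup_{h\to0+}\frac1h\int_{-h}^h\bigl(|\rho_0-\rho_*|+|m_0-\rho_*u_*|\bigr)\,dx<\delta_K.
\end{equation}
\end{theorem}

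Theorem~\ref{T1} follows by taking a small ball around $(\rho_*,\rho_*u_*)$. We may also
replace any given datum by $(\rho_*,\rho_*u_*)$ near the origin. Since $(\rho,m)$ is a
continuous function of $(\rho e^u,\rho e^{-u})$ up to the vacuum, this gives:

\begin{theorem}\label{T3} {\rm (Density of stable non-uniqueness.)}
Every datum with $\rho_0e^{\pm u_0}\in L^\infty$ can be changed on an arbitrarily short
interval so that the conclusion of Theorem~\ref{T1} holds for the new datum, and for all
data close enough to it in the uniform norm of $\rho_0e^{\pm u_0}$.
\end{theorem}

We do not decide whether a viscous regularization, with the datum held fixed, selects one
of these solutions. We also make no claim about their regularity.

On the side of uniqueness, Cheng \cite{Cheng} and Chen, Faile, and Krupa \cite{CFK} proved
that large BV solutions of \eqref{euler} are stable among bounded solutions that avoid the
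vacuum and have strong traces. The latter paper also proves uniqueness in that class for
certain data of infinite variation, among them data which oscillate sufficiently slowly
near a point. Theorem~\ref{T2} shows that oscillations periodic in $\ln|x|$ can destroy
the uniqueness of limit solutions. For small bounded data with some additional regularity,
uniqueness theorems are due to Bressan, Marconi, and Vaidya \cite{BMV} and to Cheng,
Faile, and Krupa \cite{ChFK}.

On the other side, convex integration has produced one-dimensional counterexamples in
which at most one entropy inequality is imposed. Chen, Vasseur, and Yu \cite{CVY} work
without a convex entropy. Krupa \cite{Krupa2} treats the energy inequality for a
specially chosen pressure law which is not genuinely nonlinear; see also \cite{One}.

The two main points of our proof are:
\begin{itemize}
\item an exact, discretely self-similar flow with two shocks, whose linearization has
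one unstable direction and is otherwise contracting;
\item estimates showing that this linearization governs nearby BV solutions, however
large their variation and however close they come to the vacuum.
\end{itemize}
Deriving non-uniqueness from an instability in similarity variables is the strategy of Jia
and \v Sver\'ak \cite{JS}, Vishik \cite{Vishik}, and Albritton, Bru\'e, and Colombo
\cite{ABC} for incompressible fluids. We replace their fixed point or perturbation
arguments by a shooting argument of Wa\.zewski type \cite{Wazewski}. The relative entropy
method is due to Dafermos and DiPerna \cite{Dafermos,DiPerna1}. Shifts and weights at
shocks were developed for systems by Leger and Vasseur \cite{LV} and Kang and Vasseur
\cite{KV}, and control of the shift by the dissipation appears in Krupa \cite{Krupa1}.
Lemma~\ref{shift} is a version of these results. The exponential entropies are those used
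in \cite{HW,LS}. We insert them in an interaction functional of Bony's type \cite{Bony},
which is a quantitative form of the div-curl lemma \cite{Tartar}.

The proof has four steps.

\medskip
{\sl Step 1.} In Section 3 we construct a layer of gas that vibrates in its lowest acoustic
mode with amplitude $\eps$ and is bounded by two shocks with constant Mach number of order
$\eps^{-5/2}$. Solving backward from the shocks determines the incoming streams and the
datum $(\rho_*,u_*)$.

\medskip
{\sl Step 2.} In Section 4 we reduce the linearized problem to a Mathieu equation. One mode
gains a factor $1+\pi\eps^2$ per period, while the loss due to the shocks and to the
rescaling is only of order $\eps^{5/2}$.

\medskip
{\sl Step 3.} In Section 5 we show that a small perturbation, divided by its size, converges
weakly to a solution of the linearized problem. Oscillations and concentrations are not
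seen by this limit. We prove that, when the limit vanishes, their energy decays from one
period to the next.

\medskip
{\sl Step 4.} In Section 6 we prescribe the unstable component at a fixed positive time by
adjusting the solution at an arbitrarily early time, and we pass to the limit with (B).

\section{A discretely self-similar flow with two shocks}

In Sections 3 and 4, $\eps>0$ is a small parameter, the symbol $O(\cdot)$ is uniform in
$\eps$, and
\begin{equation}\label{param}
\mu:=\eps^{5/2},\qquad\lambda:=e^{2\pi\mu},\qquad L:=\frac{\pi}{2\sqrt{1+\eps^2}}.
\end{equation}
A function of $(t,y)$ is called {\sl $\lambda$-invariant} if it is unchanged by
$(t,y)\mapsto(\lambda t,\lambda y)$.

\subsection{The flow between the shocks}

We use characteristic coordinates $\alpha=s+\xi$, $\beta=s-\xi$ on the strip $|\xi|\le2$.

\begin{lemma}\label{AB} {\rm (A periodic boundary value problem.)}
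For small $\eps$ there exist $\kappa\in\RR$, a $2\pi$-periodic function
$g=\eps\cos+O(\eps^2)$ (in the $C^2$ norm) with zero mean, and $C^2$ functions $A,B$ on the
strip such that $B(\alpha,\beta)=A(\beta,\alpha)$ and
\begin{equation}\label{ABeq}
A_\beta=-g(\alpha)B,\qquad B_\alpha=-g(\beta)A,\qquad
B=e^{-2\kappa L}A\ \text{ at }\xi=L.
\end{equation}
The functions $e^{-\mu s}A$ and $e^{-\mu s}B$ are $2\pi$-periodic in $s$ and equal to
$1+O(\eps)$.
\end{lemma}

\begin{proof}
Let $g=\eps\cos+g_1$, where $g_1$ is $2\pi$-periodic with zero mean and
$\|g_1\|_{C^2}\le\eps$. Put $A=e^{\mu\alpha}\hat A$ and $B=e^{\mu\beta}\hat B$, where
\begin{align*}
\hat A(\alpha,\beta)&=1-2Lg_1(\alpha)
+g(\alpha)\int_\beta^\alpha e^{\mu(\beta'-\alpha)}\hat B(\alpha,\beta')\,d\beta',\\
\hat B(\alpha,\beta)&=1-2Lg_1(\beta)
-g(\beta)\int_\beta^\alpha e^{\mu(\alpha'-\beta)}\hat A(\alpha',\beta)\,d\alpha'.
\end{align*}
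A Neumann series solves this system in the space of $C^2$ functions on the strip that are
$2\pi$-periodic in $s$. The solution has all the required properties except the boundary
condition. For $|\nu|\le\eps$ and $\alpha=\beta+2L$, the series gives
$$
(1+\nu)\hat A-\hat B=\nu+4Lg_1(\beta)+2L\eps(\cos\alpha+\cos\beta)+E(g_1,\nu).
$$
The remainder $E$ is $O(\eps^2)$ in $C^2$ and has Lipschitz constant $O(\eps)$ in
$(g_1,\nu)$. Moreover $\cos\alpha+\cos\beta=O(\eps^2)$, because $2L=\pi+O(\eps^2)$. The map
$(g_1,\nu)\mapsto\nu+4Lg_1$ is an isomorphism onto the periodic $C^2$ functions. By the
contraction principle, the expression above vanishes for some $(g_1,\nu)=O(\eps^2)$. We
define $\kappa$ by $e^{-2\kappa L}=(1+\nu)e^{-2\mu L}$.
\end{proof}

Let $f$ be the primitive of $g$ with zero mean, and set
\begin{equation}\label{middle}
\begin{gathered}
\ln\brho=2f(\alpha)+2f(\beta),\qquad\bar u=2f(\beta)-2f(\alpha),\\
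dt=\brho^{-1/2}(A\,d\alpha+B\,d\beta),\qquad dy=\brho^{1/2}(A\,d\alpha-B\,d\beta).
\end{gathered}
\end{equation}
Both forms are closed by \eqref{ABeq}. We take the primitives that vanish as
$s\to-\infty$. Then $t$ is even and $y$ is odd in $\xi$, and the translation
$s\mapsto s+2\pi$ multiplies $(t,y)$ by $\lambda$. Since $t_s>0$ and
$t_sy_\xi-t_\xi y_s=4AB>0$, the map $(s,\xi)\mapsto(t,y)$ is a diffeomorphism onto its
image. It sends $\{|\xi|\le L\}$ onto a region $\{t>0,\ |y|\le S(t)\}$.

We have $y_\alpha=\brho\,t_\alpha$ and $y_\beta=-\brho\,t_\beta$. Furthermore,
$\bar u+\ln\brho$ depends only on $\beta$, and $\bar u-\ln\brho$ only on $\alpha$. Hence
$V^0:=(1/\brho,\bar u)$ is a $\lambda$-invariant $C^2$ solution of \eqref{lagr}. Since
$L<2$, it is defined for $|y|\le(1+c)S(t)$ with some $c>0$.

By the boundary condition in \eqref{ABeq},
\begin{equation}\label{sigma}
\sigma(t):=S'(t)=j\,\brho(t,S(t)),\qquad j:=\tanh(\kappa L).
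\end{equation}
We compute $y(s,L)$ in two ways, by integrating $y_\xi$ from $\xi=0$ and by integrating
$y_s=j\brho\,t_s$ from $s=-\infty$. The results are $2Le^{\mu s}(1+O(\eps))$ and
$(2j/\mu)e^{\mu s}(1+O(\eps))$. Therefore
\begin{equation}\label{jk}
j=\mu L\,(1+O(\eps))>0,\qquad\kappa=\mu\,(1+O(\eps)).
\end{equation}

\subsection{The incoming streams}

On the right side of the curve $y=S(t)$ we prescribe the state
\begin{equation}\label{RH}
\brho^+=j^2\brho,\qquad\bar u^+=\bar u-M,\qquad M:=1/j-j.
\end{equation}
The jump relations $[u]=-\sigma[v]$ and $[\rho]=\sigma[u]$ hold, and
$\brho^+<\sigma<\brho$. Thus the curve is a Lax shock of the second family.

\begin{lemma}\label{outer} {\rm (Continuation to the initial line.)}
For small $\eps$, the data \eqref{RH} extend to a $\lambda$-invariant $C^1$ solution
$V^+=(1/\brho^+,\bar u^+)$ of \eqref{lagr} in the sector $\{y>0,\ 0\le t\le2y/j\}$, and
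\begin{equation}\label{outerest}
\ln\brho^+=2\ln j+O(\eps),\qquad\bar u^+=-M+O(\eps),\qquad
4t\,\brho^+|\del_y\bar u^+|\le1.
\end{equation}
\end{lemma}

\begin{proof}
We solve forward and backward from the shock curve. As long as a $C^1$ solution exists, the
invariants $R_\pm=u\pm\ln\rho$ only take values that they take on the curve. This gives the
first two estimates. The characteristic speeds are $\pm j^2(1+O(\eps))$, whereas
$\sigma=j(1+O(\eps))$. Hence, within the sector, every characteristic crosses the curve
transversally, $t/y$ increases along it, and $y$ changes by a factor $1+O(j)$.

Along the curve, $dR_\pm/dt=O(\eps/(\mu t))$, so that $\del_yR_\pm=O(\eps/(jy))$ there. We
also have
$$
(\del_t\pm\rho\,\del_y)\,\del_yR_\pm=\mp\rho_y\,\del_yR_\pm,\qquad
\rho_y=\tfrac12\rho\,\del_y(R_+-R_-).
$$
While the bound $\del_yR_\pm=O(\eps/(jy))$ holds with twice its initial constant, the
integral of $|\rho_y|\,dt$ along a characteristic is
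$O(j^2\cdot\frac{\eps}{jy}\cdot\frac yj)=O(\eps)$. For small $\eps$ the bound therefore
propagates, and the classical solution exists in the whole sector. The last estimate in
\eqref{outerest} follows, and $\lambda$-invariance follows from uniqueness.
\end{proof}

Let $V^-$ be the mirror image of $V^+$ under $(y,u)\mapsto(-y,-u)$. Define $V:=V^0$ for
$|y|<S(t)$ and $V:=V^\pm$ for $\pm y>S(t)$. This is a bounded weak solution of
\eqref{lagr}. We let $(\rho_*,u_*)$ be its initial value, expressed in the variable
$x=\int_0^y\bar v(0,y')\,dy'$, where $\bar v$ is the first component of $V$. For small
$\eps$ it has the form stated in Theorem~\ref{T2}, with $\rho_\flat=j^2$.

\section{Parametric instability of the linearized problem}

We shall see in Lemma~\ref{linearization} that the primitive $Y=(\Phi,\Psi)$ of a small
perturbation of $V$ is governed by
\begin{equation}\label{lin}
\begin{gathered}
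\del_t\Phi=\del_y\Psi,\qquad\del_t\Psi=\brho^2\,\del_y\Phi\qquad\text{for }|y|<S(t),\\
\Psi\pm\sigma\Phi=0\qquad\text{at }y=\pm S(t).
\end{gathered}
\end{equation}
In the coordinates of Section 3 the equations read $\Psi_\alpha=\brho\,\Phi_\alpha$ and
$\Psi_\beta=-\brho\,\Phi_\beta$. Put
$$
P:=e^{\kappa\beta}(\brho^{-1/2}\Psi-\brho^{1/2}\Phi),\qquad
Q:=e^{\kappa\alpha}(\brho^{-1/2}\Psi+\brho^{1/2}\Phi).
$$
By \eqref{middle} and \eqref{sigma}, the problem \eqref{lin} is equivalent to
\begin{equation}\label{PQ}
P_\alpha=-g(\alpha)e^{-2\kappa\xi}Q,\qquad Q_\beta=-g(\beta)e^{2\kappa\xi}P,\qquad
P+Q=0\ \text{ at }\xi=\pm L.
\end{equation}
The method of characteristics shows that the solution operator between any two spacelike
cross-sections is an isomorphism in $L^2$. This applies to the level curves of $s$ and of
$t$. On $H:=L^2(-S(1),S(1))^2$ we define the rescaled period map
$$
\MM:\ Y(1,\cdot)\longmapsto\lambda^{-1}Y(\lambda,\lambda\,\cdot).
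$$

\begin{theorem}\label{spectrum} {\rm (One unstable direction.)}
For small $\eps$ there are $\Lambda>1$ and a nonzero bounded linear form $\ell$ on $H$
such that $\ell\circ\MM=\Lambda\ell$ and the restriction of $\MM$ to $\ker\ell$ has
spectral radius less than $1$.
\end{theorem}

\begin{proof}
{\bf Step 1.} Let $\TT$ be the solution operator of \eqref{PQ} from $s=0$ to $s=2\pi$. Then
$\MM$ is conjugate to $e^{-2\pi(\mu+\kappa)}\TT$. The form $\Phi\,dy+\Psi\,dt$ is closed and
vanishes along both shocks, so its integral $I$ over a cross-section is conserved. Thus
$I\circ\MM=\lambda^{-2}I$. The hyperplane $\{I=0\}$ is invariant, and $\MM$ acts on the
quotient as multiplication by $\lambda^{-2}<1$. On the section $s=0$,
$$
I=\int_{-L}^L(Q-P)\,d\xi+O(\eps)\,\|(P,Q)\|_{L^2}.
$$

Let $\TT_0$ be the operator obtained by putting $\kappa=0$ in \eqref{PQ}. Then
$\|\TT-\TT_0\|=O(\eps\kappa)=O(\eps^3)$. When $\kappa=0$, the sum $\phi=P+Q$ solves
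\begin{equation}\label{wave}
\phi_{ss}-\phi_{\xi\xi}=4g(\alpha)g(\beta)\phi
=\bigl(2\eps^2(\cos2s+\cos2\xi)+O(\eps^3)\bigr)\phi,\qquad\phi|_{\xi=\pm L}=0.
\end{equation}
Its Cauchy data at $s=0$ and at $s=2\pi$ are
$$
\Theta(P,Q):=\bigl(P+Q,\ (Q-P)_\xi-2g(\xi)Q-2g(-\xi)P\bigr)\in L^2\times H^{-1}.
$$
Hence $\Theta\TT_0=\WW\Theta$, where $\WW$ is the period map of \eqref{wave}. The pair
$(\Theta,I)$ is an $O(\eps)$ perturbation of the isomorphism
$(P,Q)\mapsto(P+Q,(Q-P)_\xi,\int(Q-P))$. So $\Theta$ maps $\{I=0\}$ isomorphically onto
$L^2\times H^{-1}$, with bounds independent of $\eps$. Consequently the restriction of $\TT$
to $\{I=0\}$ is conjugate to $\WW+O(\eps^3)$.

\smallskip
{\bf Step 2.} Expand $\phi=\sum_{n\ge1}\phi_n(s)e_n(\xi)$ in normalized Dirichlet
eigenfunctions. Their frequencies are $k_n=n\sqrt{1+\eps^2}$. We use $(\phi_n,\phi_n'/k_n)$
as orthonormal coordinates on $L^2\times H^{-1}$, so that the free wave group $\mathcal R(s)$
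is a direct sum of rotations. By Duhamel's formula,
$$
\WW=\mathcal R(2\pi)+\eps^2\int_0^{2\pi}\mathcal R(2\pi-s)\,\mathcal V(s)\,\mathcal R(s)\,ds
+O(\eps^3),
$$
where $\mathcal V(s)(\phi,\phi')=(0,2(\cos2s+\cos2\xi)\phi)$.

In the integral, written in these coordinates, we may replace $L$ by $\pi/2$ with an error
$O(\eps^2)$ in operator norm. Indeed, $\mathcal V$ changes by $O(\eps^2)$ in norm,
$\mathcal R$ changes by $O(\eps^2)$ as an operator that loses one derivative, and
$\mathcal V$ gains one derivative.

For $L=\pi/2$ the frequencies are the positive integers. The interactions between different
modes then integrate to zero over a period. The diagonal entry of $\cos2\xi$ is $1/2$ for
$n=1$ and $0$ for $n\ge2$, and $\cos2s$ is resonant only for $n=1$. So the integral acts
only on the first mode. For $\phi_1=a\cos s+b\sin s$, the resonant part of the force
$\eps^2(2\cos2s+1)\phi_1$ is $2\eps^2a\cos s$. Over one period it adds $(0,2\pi\eps^2a)$ to
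$(a,b)$. The free rotation by $2\pi k_1$ adds $\pi\eps^2(b,-a)+O(\eps^4)$. Therefore
$\WW=\WW_0+O(\eps^3)$, where $\WW_0$ acts on the first mode by
$$
\begin{pmatrix}1&\pi\eps^2\\ \pi\eps^2&1\end{pmatrix}
$$
and on every other mode by a rotation.

\smallskip
{\bf Step 3.} The operator $e^{-2\pi(\mu+\kappa)}\WW_0$ is normal. By \eqref{jk} it has a
simple eigenvalue $1+\pi\eps^2+O(\mu)$, and the rest of its spectrum lies in the disc of
radius $1-\mu$. Since $\mu\ll\eps^2$, its resolvent on the unit circle has norm at most
$1/\mu$. Since $\eps^3\ll\mu$, an $O(\eps^3)$ perturbation has no spectrum on the unit
circle, and its spectral projection for the exterior still has rank one. The corresponding
eigenvalue $\Lambda$ is real and within $O(\eps^3)$ of the unperturbed one, so $\Lambda>1$.

By Step 1, the only point of the spectrum of $\MM$ outside the open unit disc is the simple
eigenvalue $\Lambda$. Its spectral projection defines $\ell$.
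\end{proof}

\section{Relative entropy estimates}

From now on $\eps$ is fixed and small. We also fix $K$ so large that the closures of the
ranges of $V^0$ and $V^\pm$ lie in the interior of
$$
\KK:=\{(v,u):\ e^{|u|}\le Kv\},
$$
which is $\KK_K$ without the vacuum, in Lagrangian variables. The positive constants $c,C$
depend only on $\eps$ and $K$. In particular, they never depend on the total variation of a
solution.

\subsection{Three relative entropies}

Let $U\in\KK$, and let $V=(\bar v,\bar u)$ be a value of $V^0$ or $V^\pm$. With
$\brho=1/\bar v$, $\varrho:=\rho/\brho$ and $\omega:=\sqrt2\,(u-\bar u)$, we define the
following functions of $(U|V)$:
\begin{equation}\label{rel}
\begin{aligned}
\eta_0&=\tfrac12(u-\bar u)^2+\varrho^{-1}-1+\ln\varrho,&\qquad
q_0&=(u-\bar u)(\rho-\brho),\\
\eta_\pm&=\varrho e^{\pm\omega}+\varrho^{-1}-2\mp\omega,&
q_\pm&=\pm\frac{\brho}{\sqrt2}\bigl(\varrho^2e^{\pm\omega}-2\varrho+1\mp\omega\bigr).
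\end{aligned}
\end{equation}
The first line is the relative entropy pair of the energy $u^2/2-\ln v$. The second is that
of the convex entropy $\rho e^{\pm\sqrt2u}$, divided by $\brho e^{\pm\sqrt2\bar u}$. Thus
$\eta_i\ge0$ for $i\in\{0,+,-\}$. If $U$ is a BV solution and $V$ a $C^1$ solution, the
usual computation \cite{Dafermos,DiPerna1} gives
\begin{equation}\label{relineq}
\del_t\eta_i+\del_yq_i\le\mathcal S_i,\qquad
\mathcal S_0=-\bar u_y\,p(U|V),\qquad p(U|V):=\brho\,(\varrho-1)^2/\varrho,
\end{equation}
with equality for smooth $U$. Here $\mathcal S_\pm$ is a linear combination of $\eta_\pm$,
$q_\pm$ and $p(U|V)$, with coefficients bounded by $C|\nabla V|$. We also set
$$
J:=(u-\bar u)^2+(v-\bar v)(\rho-\brho),\qquad\NN:=\min(|U-V|,1)\,\eta_0.
$$
On $\KK$ we have $v\ge1/K$ and $|u|\le\ln(Kv)$. Hence $\eta_0$ is comparable to
$\min(|U-V|^2,|U-V|)$, and
\begin{equation}\label{dom}
\eta_\pm+|q_0|+|q_\pm|+p(U|V)+|J|\le C\eta_0,\qquad|F(U)-F(V)|\le C|U-V|.
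\end{equation}
In particular, for every interval $I$,
\begin{equation}\label{L1}
\int_I|U-V|\le C\Bigl(|I|\int_I\eta_0\Bigr)^{1/2}+C\int_I\eta_0.
\end{equation}
We fix $c_*\ge\max(K,1)$ such that $|q_0|\le c_*\eta_0$.

The remainder $\NN$ is cubic near $V$, but it is as large as $\eta_0$ for states far from
$V$. The next lemma will be used to control it.

\begin{lemma}\label{det} {\rm (A positive determinant.)}
The function $D:=\eta_-q_+-\eta_+q_-$ is non-negative. For every $\vartheta>0$ there is
$C_\vartheta$ such that $\NN\le\vartheta\eta_0+C_\vartheta D$ on $\KK$.
\end{lemma}

\begin{proof}
From \eqref{rel},
\begin{align*}
\frac{\varrho D}{\sqrt2\,\brho}
&=(\varrho^2\cosh\omega-2\varrho+1)^2
-\varrho\,(\varrho\sinh\omega-\omega)(\varrho^2\sinh\omega-\omega)\\
&=\varrho^4+(1-2\varrho)^2+2\varrho^2(1-2\varrho)\cosh\omega
+\varrho^2(1+\varrho)\,\omega\sinh\omega-\varrho\omega^2\\
&=\Bigl((\varrho-1)^2-\frac{\varrho\omega^2}2\Bigr)^2
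+2\varrho^2\sum_{n\ge3}\bigl(n+1+(n-2)\varrho\bigr)\frac{\omega^{2n}}{(2n)!}.
\end{align*}
So $D>0$ unless $U=V$. As $v\to\infty$ in $\KK$, we have $\varrho\to0$ and
$\varrho\omega^2\to0$, whence $D\ge cv\ge c\eta_0$. By compactness,
$\eta_0\le C_\vartheta D$ wherever $|U-V|\ge\vartheta$. Elsewhere $\NN\le\vartheta\eta_0$.
\end{proof}

\subsection{Weights and shifts}

Between the shocks, \eqref{relineq} allows $\int\eta_0$ to grow by a factor $1+O(\eps)$ per
period, which is much larger than $\lambda$. We remove this apparent growth by weighting the
two wave families differently.

\begin{lemma}\label{weights} {\rm (Characteristic weights.)}
On the domain of $V^0$ there are $\lambda$-invariant, locally Lipschitz functions $a_0>0$
and $a_\pm\ge0$, with $a_\pm=0$ on $|y|=S(t)$, and a $C^1$ function $\Gamma$ with $t\Gamma$
$\lambda$-invariant, such that the following holds. For every BV solution with values in
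$\KK$, the functions $\hat\eta:=\sum a_i\eta_i(U|V^0)$ and $\hat q:=\sum a_iq_i(U|V^0)$
satisfy
\begin{equation}\label{sharp}
\del_t\hat\eta+\del_y\hat q\le\frac{\hat\eta}{2t}+\Gamma J+\frac Ct\,\NN.
\end{equation}
\end{lemma}

\begin{proof}
Let $\theta:=1-\kappa/\mu$, so that $|\theta|\le1/2$ by \eqref{jk}, and put
$$
\varpi_+:=t^{-\theta}e^{-\kappa\beta}\,t_\beta,\qquad
\varpi_-:=t^{-\theta}e^{-\kappa\alpha}\,t_\alpha.
$$
These functions are positive and $\lambda$-invariant. Their ratio
$\varpi_+/\varpi_-=e^{2\kappa\xi}B/A$ is $1+O(\eps)$, and it equals $1$ at $\xi=\pm L$.
Write $D_\pm:=\del_t\pm\brho\,\del_y$, so that $\del_\alpha=t_\alpha D_+$ and
$\del_\beta=t_\beta D_-$. The relation
$(\brho\,t_\alpha)_\beta+(\brho\,t_\beta)_\alpha=0$ gives
$t_{\alpha\beta}=-t_\alpha t_\beta\,\brho_t/\brho$. Hence
\begin{equation}\label{transport}
D_\pm\varpi_\pm+\frac{\brho_t}{\brho}\,\varpi_\pm=-\frac\theta t\,\varpi_\pm.
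\end{equation}

Let $w:=u-\bar u-\brho(v-\bar v)$ and $z:=u-\bar u+\brho(v-\bar v)$. The linearization of
\eqref{lagr} at $V^0$ is
$$
D_+w=\frac{D_-\brho}{2\brho}(w-z),\qquad D_-z=\frac{D_+\brho}{2\brho}(z-w).
$$
Together with \eqref{transport}, these equations imply
\begin{equation}\label{quad}
\del_t\frac{\varpi_+w^2+\varpi_-z^2}4+\del_y\frac{\brho\,(\varpi_+w^2-\varpi_-z^2)}4
=-\frac\theta t\,\frac{\varpi_+w^2+\varpi_-z^2}4+\Gamma wz,
\end{equation}
where $\Gamma:=-(\varpi_+D_-\brho+\varpi_-D_+\brho)/(4\brho)$.

At $U=V^0$, the quadratic parts of $4\eta_0$, $4\eta_\pm$ and $J$ are respectively
$$
w^2+z^2,\qquad(2\pm\sqrt2)w^2+(2\mp\sqrt2)z^2,\qquad wz.
$$
Those of the fluxes are obtained by multiplying $w^2$ by $\brho$ and $z^2$ by $-\brho$. We
choose
$$
a_\pm:=\frac{\max(\pm(\varpi_+-\varpi_-),0)}{2\sqrt2},\qquad
a_0:=\frac{\varpi_++\varpi_-}2-2(a_++a_-)>0.
$$
The quadratic parts of $\hat\eta$ and $\hat q$ are then the density and the flux in
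\eqref{quad}.

By \eqref{relineq}, the left side of \eqref{sharp} is at most
$$
\mathcal S:=\sum_i(\eta_i\,\del_ta_i+q_i\,\del_ya_i+a_i\mathcal S_i).
$$
For smooth $U$ equality holds, as an algebraic identity in $(U,\del_yU)$. Expand this
identity to second order in $U-V^0$ and its derivative, and compare with \eqref{quad}. We
find that $\mathcal S$ and $-\theta\hat\eta/t+\Gamma J$ have the same quadratic part. By
\eqref{dom} both are bounded in absolute value by $C\eta_0/t$ on $\KK$. So they differ by at
most $C\NN/t$.
\end{proof}

We recall that a BV solution has one-sided traces on every Lipschitz curve $y=X(t)$. For
almost every $t$, these traces either coincide or form a Lax shock with speed $\dot X(t)$;
see \cite{Dafermos,LV}.

\begin{lemma}\label{shift} {\rm (Dissipation at a shifted shock.)}
There is $a_\sharp>0$ with the following property. Let $U$ be a BV solution for
$t\ge\bar t>0$ with values in $\KK$. Then there is a curve $X$ with $X(\bar t)=S(\bar t)$ and
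$|\dot X|\le2c_*$ such that, for $a\ge a_\sharp$ and almost every $t$ at which $|X-S|/t$ is
small enough,
\begin{equation}\label{diss}
\begin{split}
&(\dot X\eta_0-q_0)(U_l|V_l)-a\,(\dot X\eta_0-q_0)(U_r|V_r)\\
&\qquad\le-c\bigl(\eta_0(U_l|V_l)+\eta_0(U_r|V_r)+|\dot X-\sigma|^2\bigr)+C|X-S|^2/t^2.
\end{split}
\end{equation}
Here $U_l=U(t,X-)$, $U_r=U(t,X+)$, $V_l=V^0(t,X)$ and $V_r=V^+(t,X)$. The constants and the
smallness threshold are locally uniform in $a$.
\end{lemma}

\begin{proof}
We first evaluate $V_l,V_r$ at $(t,S(t))$ and prove \eqref{diss} without its last term. Let
$\brho$ be the density of $V_l$. By \eqref{RH}, the density of $V_r$ is $j\sigma$, and
$$
q_0(V_r|V_l)=\brho\,\frac{(1-j^2)^2}j>\frac{3\brho}{4j}\ge\frac\sigma2\,\eta_0(V_r|V_l).
$$
Since $j$ is small, there is $\vartheta_0>0$ such that $|U-V_r|\le\vartheta_0$ implies
\begin{equation}\label{ball}
\rho<\frac\sigma2,\qquad q_0(U|V_r)\le\frac\sigma4\,\eta_0(U|V_r),\qquad
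\Bigl(\frac\sigma2\,\eta_0-q_0\Bigr)(U|V_l)\le-c.
\end{equation}
Let $\mathsf c(t,U)$ equal $\sigma/2$ for $|U-V_r|\le\vartheta_0/2$, equal $2c_*$ for
$|U-V_r|\ge\vartheta_0$, and be affine in $|U-V_r|$ in between. Let $X$ be a Filippov
solution of $\dot X=\mathsf c(t,U(t,X))$. For almost every $t$, $\dot X$ lies between
$\mathsf c(t,U_l)$ and $\mathsf c(t,U_r)$.

Suppose that $U_l=U_r=U$. By \eqref{ball} and the choice of $c_*$,
$$
(\dot X\eta_0-q_0)(U|V_r)\ge c\,\eta_0(U|V_r).
$$
The first term in \eqref{diss} is at most $-c$ if $|U-V_r|\le\vartheta_0/2$, and at most
$C\eta_0(U|V_r)$ otherwise. For large $a$ the left side is thus at most
$-c(1+\eta_0(U|V_r))$, which suffices.

Suppose that $U_l\ne U_r$. Since $\dot X\ge\sigma/2$, this is a shock of the second family,
with $\rho_r<\dot X<\rho_l\le K<2c_*$. One of the traces must therefore lie in the ball
$|U-V_r|\le\vartheta_0$, and by \eqref{ball} it is $U_r$. The second term on the left of
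\eqref{diss}, with its sign, is then at most $-ca|U_r-V_r|^2$. The jump relations
$$
\rho_l=\dot X^2/\rho_r,\qquad u_l=u_r+\dot X(v_r-v_l)
$$
give $|U_l-V_l|\le C(|U_r-V_r|+|\dot X-\sigma|)$. They also show that the first term is a
smooth function $G(U_r,\dot X)$ whose gradient vanishes at $(V_r,\sigma)$. For $k\ge1/2$ we
compute, using $\ln k\le k-1$,
\begin{align*}
-\frac{G(V_r,k\sigma)}{\brho}
&=\frac{(k-1)^2(k+j^2)(k+2-j^2)}{2jk}-jk\,(k^{-2}-1+2\ln k)\\
&\ge\Bigl(\frac1j-4j\Bigr)(k-1)^2.
\end{align*}
Consequently
$$
G(U_r,\dot X)\le-c|\dot X-\sigma|^2+C|U_r-V_r|\bigl(|U_r-V_r|+|\dot X-\sigma|\bigr),
$$
and the claim follows for large $a$.

Finally, evaluating $V_l,V_r$ at $X$ instead of $S$ changes them by at most $C|X-S|/t$. The
derivatives of $\eta_0,q_0$ with respect to $V$ are bounded by
$C|U-V|\le C(\eta_0^{1/2}+\eta_0)$. Young's inequality now gives \eqref{diss}.
\end{proof}

\subsection{Estimates over one period}

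Let $t_n:=\lambda^n$. Fix $Y_*\in C_c^\infty(-S(1),S(1))^2$ with $\ell(Y_*)=1$.

\begin{definition}\label{pert}
Let $n_0<n_1$ be integers, $\tau\in\RR$ and $0<\delta\le1$. A $(\tau,\delta)$-perturbation
on $[t_{n_0},t_{n_1}]$ is a BV solution $U$ for $t\ge t_{n_0}$, with values in $\KK$, such
that at $t=t_{n_0}$
\begin{gather}
U=V+\tau\,Y_*'(y/t)\qquad\text{for }|y|<S(t),\label{seed}\\
\int_{S(t)<|y|<h}\eta_0(U|V)\,dy\le\delta^2h\qquad\text{for }0<h\le5c_*t_{n_1}.\label{small}
\end{gather}
\end{definition}

With such a solution we associate the locally Lipschitz potential $Y=(\Phi,\Psi)$ defined by
$$
\del_yY=U-V,\qquad\del_tY=F(V)-F(U),\qquad Y(t_{n_0},\pm S(t_{n_0}))=0,
$$
and the {\sl unstable components}
$$
\ell_n:=\ell\bigl(t_n^{-1}\,Y(t_n,t_n\,\cdot)\bigr).
$$
Note that $\ell_{n_0}=\tau$.

Away from the shocks the perturbation stays of size $\delta$. More precisely, if
$t\ge t_{n_0}$ and $c_*t\le h\le c_*t_{n_1}$, then
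\begin{equation}\label{far}
\int_{2h<|y|<4h}\eta_0(U|V)(t,y)\,dy\le C\delta^2h,\qquad
\sup_{2h\le|y|\le4h}|Y(t,y)|\le C\delta h.
\end{equation}
Indeed, the backward trapezoids with speed $c_*$ issuing from these two intervals stay in
$h\le|y|\le5h$, where $|\nabla V|\le C/h$. The first bound follows from \eqref{relineq},
\eqref{small} and Gronwall's lemma. The second holds at $t_{n_0}$ by \eqref{small} and
\eqref{L1}. By the first bound and \eqref{L1}, the mean of $Y$ over each interval changes by
at most $C\delta t$, and its oscillation is at most $C\delta h$.

Let $X^+$ be the curve of Lemma~\ref{shift} starting at time $t_{n_0}$, and let $X^-$ be the
corresponding curve for the left shock. Put $\zeta^\pm:=X^\pm\mp S$ and
$\zeta:=(\zeta^-,\zeta^+)$. While $|\zeta|/t$ is small, define $V^X$ to be $V^0$ between the
two curves and $V^\pm$ outside. For the rest of this section, relative quantities are taken
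with respect to $V^X$, and $b(t)$ denotes the sum of the four traces of $\eta_0$ on $X^\pm$.

Let $\chi=\chi_0(|y|/(c_*t))$, where $0\le\chi_0\le1$ is smooth, equals $1$ on $[0,2]$ and
vanishes on $[3,\infty)$. With $a_*:=a_\sharp\sup a_0$ we set
$$
\EE(t):=\int_{X^-}^{X^+}\hat\eta\,dy+a_*\int_{\RR\setminus[X^-,X^+]}\chi\eta_0\,dy,\qquad
d(t)^2:=\frac{\EE(t)}t+\frac{|\zeta(t)|^2}{t^2}.
$$
We put $d(t)=\infty$ when $|\zeta|/t$ exceeds a fixed small threshold. The quantity $\EE$ is
comparable to $\int\chi\eta_0\,dy$, and all these definitions are compatible with dilations
by powers of $\lambda$. If $t\le t_{n_1}$ and $d(t)\le1$, then \eqref{far}, \eqref{L1} and
the bound $\int|V^X-V|\,dy\le C|\zeta|$ give
\begin{equation}\label{Ybound}
|Y(t,y)|\le C(d(t)+\delta)\,t\qquad\text{for }|y|\le2c_*t.
\end{equation}
Finally, let $Y^0=(\Phi^0,\Psi^0)$ and $Y^\pm$ be the potentials of $U-V^0$ and $U-V^\pm$
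that coincide with $Y$ on $|y|\le S(t)$ and on $\pm y\ge S(t)$, respectively.

\begin{lemma}\label{period} {\rm (Contraction up to lower-order terms.)}
There is $d_0>0$ such that the following holds. Let $U$ be a $(\tau,\delta)$-perturbation on
an interval containing $[1,\lambda]$, and suppose that $d(1)+\delta\le\bar d\le d_0$. Then
\begin{equation}\label{lip}
\sup_{1\le t\le\lambda}d(t)^2+\int_1^\lambda(b+|\dot\zeta|^2)\,dt\le C\bar d^{\,2}
\end{equation}
and
\begin{equation}\label{contract}
\frac{\EE(\lambda)}\lambda\le\lambda^{-1/2}\,\EE(1)
+C\bigl(\bar d\,\sup|\Phi^0|+\sup|\zeta|^2+\delta^2\bigr)+o(\bar d^{\,2}).
\end{equation}
The suprema are taken over $1\le t\le\lambda$, $X^-\le y\le X^+$, and the last term is
uniform in $U$ as $\bar d\to0$.
\end{lemma}

\begin{proof}
We differentiate $\EE$. Between the shifts we use \eqref{sharp}. Outside, we have
$p(U|V^X)\le2\brho\,\eta_0+C\NN$, so \eqref{outerest} gives
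$\mathcal S_0\le\eta_0/(2t)+C\NN/t$. The derivatives of $\chi$ contribute at most
$C\delta^2$, by \eqref{far}. On $X^\pm$ we apply \eqref{diss} with $a=a_*/a_0$. There
$a_\pm\le C|\zeta|$, so the terms containing $a_\pm$ are at most $C|\zeta|b$ and can be
absorbed. On $[1,\lambda]$, as long as $|\zeta|$ is small, we obtain in the sense of
distributions
\begin{equation}\label{main}
\frac{d\EE}{dt}+c\,(b+|\dot\zeta|^2)\le\frac{\EE}{2t}+\int_{X^-}^{X^+}\Gamma J\,dy
+C\int\chi\NN\,dy+C(|\zeta|^2+\delta^2).
\end{equation}
The right side is at most $C(\EE+|\zeta|^2+\delta^2)$. Gronwall's lemma for
$\EE+|\zeta|^2$ and a continuity argument give \eqref{lip}.

To prove \eqref{contract}, we multiply \eqref{main} by $t^{-1/2}$ and integrate in time. Two
terms remain to be estimated. Between the shifts, the momentum equation gives
$$
J=\del_t\bigl(\Phi^0(u-\bar u)\bigr)+\del_y\bigl(\Phi^0(\rho-\brho)\bigr).
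$$
By \eqref{lip} and \eqref{L1}, the $L^1$ norm of $U-V^0$ is at most $C\bar d$ on each time
slice of this region and on both of its lateral sides. Integration by parts therefore bounds
the integral of $t^{-1/2}\Gamma J$ by $C\bar d\sup|\Phi^0|$.

Next, by \eqref{relineq}, \eqref{dom}, \eqref{far} and \eqref{lip}, on $(1,\lambda)\times\RR$
we have
$$
\del_t(\chi\eta_\pm)+\del_y(\chi q_\pm)\le\mathfrak m,\qquad
\sup_t\int\chi\eta_\pm\,dy\le C\bar d^{\,2},
$$
where $\mathfrak m$ is a non-negative measure of total mass at most $C\bar d^{\,2}$. It
includes the line measures $Cb\,dt$ on the shifts. Consider
$$
\mathcal Q(t):=\iint_{y<y'}(\chi\eta_+)(t,y)\,(\chi\eta_-)(t,y')\,dydy',\qquad
0\le\mathcal Q\le C\bar d^{\,4}.
$$
The fluxes contribute $-\int\chi^2D\,dy$ to $d\mathcal Q/dt$. Since $\eta_\pm\ge0$, the time
integral of the other contributions is at most $C\bar d^{\,4}$. The functions involved are
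bounded and compactly supported in $y$, so the computation is justified by mollification.
Hence
$$
\int_1^\lambda\!\!\int\chi^2D\,dydt\le C\bar d^{\,4}.
$$
The function $\chi-\chi^2$ is supported where \eqref{far} applies. By Lemma~\ref{det},
$$
\int_1^\lambda\!\!\int\chi\NN\,dydt\le C\bigl(\vartheta\bar d^{\,2}
+C_\vartheta\bar d^{\,4}+\delta^2\bigr)
$$
for every $\vartheta>0$. This proves \eqref{contract}.
\end{proof}

\subsection{Passage to the linearized problem}

\begin{lemma}\label{linearization} {\rm (Linearization along rough solutions.)}
Let $U_i$ be $(\tau_i,\delta_i)$-perturbations on intervals $[T_i,\lambda]$ with $T_i\le1$.
Suppose that $d(t)\le d_i$ on these intervals, where $d_i\to0$ and $\delta_i/d_i\to0$. Then,
along a subsequence, either $T_i$ is a constant $T_\infty$ or $T_i\to T_\infty:=0$, and there
is a solution $Y_\infty$ of \eqref{lin} with $|Y_\infty|\le Ct$ such that
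$$
Y_i(t,\cdot)/d_i\to Y_\infty(t,\cdot)\quad\text{in }L^2(-S(t),S(t))
$$
for every positive $t\in[T_\infty,\lambda]$. If $Y_\infty=0$, then on compact intervals of
such times $\zeta_i/d_i\to0$ uniformly, and $Y_i^0/d_i\to0$ uniformly between the shifts.
\end{lemma}

\begin{proof}
The alternative for $T_i$ holds because the $T_i$ are powers of $\lambda$. We work on a
compact interval of positive times and in $|y|\le4c_*\lambda$, and then use a diagonal
argument. By \eqref{lip}, $\zeta_i/d_i$ is bounded in $H^1$. We may assume that it converges
uniformly to some $\zeta_\infty$.

The shifts bound three regions, in which we consider $Y_i^-$, $Y_i^0$ and $Y_i^+$
respectively. These potentials are bounded by $Cd_i$, by \eqref{Ybound} and \eqref{far}.
Between two points of one region at a small distance $\vartheta$, the corresponding potential
changes by at most $C(d_i\vartheta^{1/2}+d_i^2)$. For equal times this is \eqref{L1}. For
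different times, compare with the mean over a nearby interval of length $\vartheta$ that
stays in the region; such an interval exists because the shifts are uniformly Lipschitz. By
the Arzel\`a--Ascoli argument, the three potentials divided by $d_i$ converge, uniformly on
their regions, to continuous functions $Y_\infty^-$, $Y_\infty$, $Y_\infty^+$.

At each time, $U_i-V^X$ is the sum of a function of size $Cd_i$ in $L^2$ and one of size
$Cd_i^2$ in $L^1$. So the limits have square integrable derivatives. Moreover,
$$
F(U)-F(V)-F'(V)(U-V)=(0,p(U|V)),
$$
and $p(U_i|V^X)$ has size $Cd_i^2$ in $L^1$. Hence each limit solves the differential
equations in \eqref{lin}, with the density $\brho$ of its own region.

By \eqref{far}, $Y_\infty^\pm=0$ for $2c_*t\le|y|\le4c_*\lambda$. If $T_\infty>0$, then
$Y_\infty^\pm$ also vanishes at $t=T_\infty$, by \eqref{small}. Take a point with
$S(t)<|y|<2c_*t$. As seen in the proof of Lemma~\ref{outer}, its backward characteristic
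triangle stays in the outer region, in $|y|\le4c_*\lambda$, and away from $y=0$. Uniqueness
for the linear equations gives $Y_\infty^\pm=0$ at that point.

The difference $Y_i^0-Y_i^\pm$ is the potential of $V^\pm-V^0$ that vanishes on $y=\pm S(t)$.
Evaluating it at $X_i^\pm$, dividing by $d_i$ and passing to the limit, we get
$$
Y_\infty(t,\pm S(t))=(V^\pm-V^0)(t,\pm S(t))\;\zeta^\pm_\infty(t).
$$
Since $[u]=\mp\sigma[v]$ on these shocks, this gives the boundary conditions in \eqref{lin}.
It also shows that $\zeta_\infty=0$ if $Y_\infty=0$. Finally, \eqref{Ybound} gives
$|Y_\infty|\le Ct$ and, by dominated convergence, the convergence in $L^2$.
\end{proof}

\section{Construction and convergence of the solutions}

We first show that a perturbation can leave a neighborhood of $V$ only through its unstable
component.

\begin{theorem}\label{block} {\rm (Confinement and expansion.)}
There are $C_1,r_0>0$ with the following property. Let $0<r\le r_0$, let $U$ be a
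$(\tau,r^2)$-perturbation on $[t_{n_0},t_{n_1}]$, and suppose that $|\ell_n|\le r$ for
$n_0\le n<n_1$. Then
\begin{equation}\label{blockest}
\sup_{t_{n_0}\le t\le t_{n_1}}d(t)\le C_1r,\qquad
|\ell_{n_1}-\Lambda\ell_{n_1-1}|\le\frac{\Lambda-1}2\,r.
\end{equation}
\end{theorem}

\begin{proof}
Suppose that no constants give the first estimate. Then for each $i$ there is a perturbation
$U_i$ satisfying the hypotheses with $r_i\le i^{-2}$, for which $d$ exceeds $d_i:=ir_i$
somewhere. Initially $d(t_{n_0})\le Cr_i$. Let $[t_n,t_{n+1}]$ be the first period on which
$d$ exceeds $d_i$, and dilate so that $t_n=1$. For large $i$ we have $d\le d_i$ up to time
$1$. By \eqref{lip},
\begin{equation}\label{lower}
d\le Cd_i\ \text{ up to time }\lambda,\qquad d(1)\ge c\,d_i.
\end{equation}
Repeated use of \eqref{lip} also shows that the number of periods before time $1$ tends to
infinity with $i$.

Lemma~\ref{linearization} now gives a solution $Y_\infty$ of \eqref{lin} for $0<t\le\lambda$.
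Its rescaled slices $Z_n:=t_n^{-1}Y_\infty(t_n,t_n\,\cdot)$, $n\le0$, are bounded in $H$. They
lie in $\ker\ell$, because $r_i/d_i\to0$. Since $Z_n=\MM^kZ_{n-k}$ for every $k\ge0$,
Theorem~\ref{spectrum} implies $Y_\infty=0$.

Consequently, on each fixed period, all the error terms in \eqref{contract} are $o(d_i^2)$.
The numbers
$$
E_n:=\limsup_{i\to\infty}\frac{\EE_i(t_n)}{t_n\,d_i^2}\le1,\qquad n\le0,
$$
thus satisfy $E_n\le\lambda^{-1/2}E_{n-1}$, and so $E_0=0$. We also have $\zeta_i(1)/d_i\to0$.
This contradicts \eqref{lower}.

Suppose next that the second estimate fails along a sequence $r_i\to0$. Dilate so that
$n_1=1$, and apply Lemma~\ref{linearization} with $d_i=C_1r_i$. Since
$\ell\circ\MM=\Lambda\ell$, we get $(\ell_1-\Lambda\ell_0)/r_i\to0$ along a subsequence, which
is a contradiction.
\end{proof}

We fix $r\le r_0$ so small that $C_1r\le1$ and that the states in \eqref{seed} belong to $\KK$
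for $|\tau|\le r$.

\begin{lemma}\label{shoot} {\rm (Shooting.)}
Let $n_0<n_1$. On $|y|>S(t_{n_0})$, let data of bounded variation be given which take values
in $\KK$, equal one constant state for large $|y|$, and satisfy \eqref{small} with
$\delta=r^2$. Complete them by \eqref{seed}. Then for each $\ell_*\in[-r,r]$ there is
$\tau\in[-r,r]$ such that the BV solution satisfies
$$
|\ell_n|\le r\quad(n_0\le n\le n_1),\qquad\ell_{n_1}=\ell_*.
$$
\end{lemma}

\begin{proof}
The difference of the potentials for two values $\tau,\tau'$ is
$\int_{-\infty}^y(U^\tau-U^{\tau'})\,dy'$. By (A), each $\ell_n$ is therefore continuous in
$\tau$. We construct nested closed intervals $I_n$ with $\ell_n(I_n)=[-r,r]$, starting from
$I_{n_0}=[-r,r]$.

Given $I_n$ with $n<n_1$, Theorem~\ref{block} applies on $[t_{n_0},t_{n+1}]$ for every
$\tau\in I_n$. It gives $\ell_{n+1}>r$ where $\ell_n=r$, and $\ell_{n+1}<-r$ where
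$\ell_n=-r$. By continuity, $\ell_{n+1}$ maps some closed subinterval $I_{n+1}$ exactly onto
$[-r,r]$. It remains to choose $\tau\in I_{n_1}$ with $\ell_{n_1}=\ell_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
We may increase $K$, so we assume that it is as in Section 5. By \eqref{hyp}, the integral
appearing there is at most $\delta_Kh$ for all $h\le h_0$, with some $h_0>0$.

\smallskip
{\bf Step 1.} Since $\KK_K$ is convex, we can approximate $(\rho_0,m_0)$ in $L^1_{loc}$ by
data $(\rho_0^N,m_0^N)$ with values in $\KK_K$ and with the following properties. They equal
$(\rho_*,\rho_*u_*)$ for $|x|<1/N$. Outside this interval they have bounded variation and a
positive lower bound on the density, and they equal one constant state for large $|x|$.
Finally,
$$
\int_{-h}^h\bigl(|\rho_0^N-\rho_*|+|m_0^N-\rho_*u_*|\bigr)\,dx\le2\delta_Kh
\qquad\text{for }h\le h_0.
$$
Let $y^N(x):=\int_0^x\rho_0^N$ and $y_*(x):=\int_0^x\rho_*$. Then $|y^N-y_*|\le2\delta_K|x|$
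for $|x|\le h_0$. If $\delta_K$ is small, both functions are comparable to $x$. Since
$|y\,\del_yV(0,y)|\le C$, the values of $V(0,\cdot)$ at $y^N(x)$ and at $y_*(x)$ differ by at
most $C\delta_K$. Moreover,
$$
\rho\,\eta_0(U|V)\le C\rho\,|U-V|\le C\bigl(|\rho-\brho|+|m-\brho\bar u|\bigr).
$$
Hence the Lagrangian form $U_0^N$ of the approximate data satisfies
$$
\int_{|y|<h}\eta_0\bigl(U_0^N\,|\,V(0,\cdot)\bigr)\,dy\le C\delta_Kh\qquad\text{for }h\le ch_0.
$$
We now fix $\delta_K$ so small that $C\delta_K\le r^4/2$. We also fix $n_1$, independently of
$N$, with $t_{n_1}<T$ and $5c_*t_{n_1}\le ch_0$.

\smallskip
{\bf Step 2.} Let $y_N:=y_*(1/N)$. At a time $t_{n_0}$ with $S(t_{n_0})<y_N$, prescribe
$V(t_{n_0},\cdot)$ on $S(t_{n_0})<|y|<y_N$ and $U_0^N$ on $|y|>y_N$. As $t\to0$, $V(t,\cdot)$
tends to $V(0,\cdot)$ uniformly on $|y|\ge y_N$. So \eqref{small} holds with $\delta=r^2$ if
$n_0=n_0(N)\to-\infty$ fast enough. Fix $\ell_*\in[-r,r]$, and let $U_N$ be the solution given
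by Lemma~\ref{shoot}, with potential $Y_N$.

Let $\bar Y$ be the Lipschitz function with $\del_y\bar Y=V$, $\del_t\bar Y=-F(V)$ and
$\bar Y(0,0)=0$. Put
$$
(x_N,\Pi_N):=\bar Y+Y_N.
$$
Then $x_N$ is an Eulerian position for $U_N$, and the change of variables $y\mapsto x_N(t,y)$
turns $U_N$ into a BV solution $(\rho_N,m_N)$ of \eqref{euler} with values in $\KK_K$. Outside
an interval that shrinks to the origin, its value at time $t_{n_0}$ is obtained from
$(\rho_0^N,m_0^N)$ by a translation on each side, and these translations tend to zero. So this
value converges to $(\rho_0,m_0)$ in $L^1_{loc}$.

We translate time by $t_{n_0}\to0$ and apply (B). A subsequence converges to a limit solution
$(\rho,m)$ with data $(\rho_0,m_0)$. The untranslated solutions converge in $L^1_{loc}$ to the
same limit.

\smallskip
{\bf Step 3.} We show that $\ell_*$ is determined by the restriction of $(\rho,m)$ to $0<t<T$.
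As functions of $(t,x)$, the mass coordinate and $\Pi_N$ satisfy
$$
dy=\rho_N\,dx-m_N\,dt,\qquad d\Pi_N=m_N\,dx-(m_N^2/\rho_N+\rho_N)\,dt.
$$
They are uniformly Lipschitz, and they tend to zero at points that tend to the origin. Hence
they converge locally uniformly to the corresponding potentials $y_\infty,\Pi_\infty$ of
$(\rho,m)$ that vanish at the origin.

Let $t=t_{n_1}$ and $|y|\le S(t)$. By \eqref{blockest} and \eqref{Ybound}, the values
$Y_N(t,y)$, and thus $x_N(t,y)$, are uniformly bounded. The function $y_\infty(t,\cdot)$ is
non-decreasing. So, for all but countably many $y$, the equation $y_\infty(t,x)=y$ has at most
one solution $x$. For such $y$, the sequence $x_N(t,y)$ converges to this solution $x$, and
$\Pi_N(t,y)$ converges to $\Pi_\infty(t,x)$.

By dominated convergence, $Y_N(t,\cdot)$ converges in $L^2(-S(t),S(t))$ to a function
determined by $(\rho,m)$ on $0<t<T$. Since $\ell_{n_1}=\ell_*$ for every $N$, this function
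determines $\ell_*$. Different values of $\ell_*\in[-r,r]$ therefore give limit solutions
which are distinct on $0<t<T$. This proves Theorem~\ref{T2}, and with it Theorems~\ref{T1}
and~\ref{T3}.
\end{proof}

\newcommand{\auth}{\textsc}
\begin{thebibliography}{99}

\bibitem{ABC} \auth{Albritton D., Bru\'e E., and Colombo M.,}
Non-uniqueness of Leray solutions of the forced Navier--Stokes equations,
Ann. of Math. 196 (2022), 415--455.

\bibitem{Bony} \auth{Bony J.-M.,}
Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann en
dimension 1 d'espace, Journ\'ees \'Equations aux D\'eriv\'ees Partielles,
Saint-Jean-de-Monts, 1987.

\bibitem{Bressan} \auth{Bressan A.,}
One dimensional hyperbolic conservation laws: past and future, arXiv:2310.16707.

\bibitem{BMV} \auth{Bressan A., Marconi E., and Vaidya G.,}
Uniqueness domains for $L^\infty$ solutions of $2\times2$ hyperbolic conservation laws,
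arXiv:2505.00420.

\bibitem{CFK} \auth{Chen G., Faile C., and Krupa S.G.,}
Solutions to conservation laws are H\"older-stable in $L^2$ in the weak-BV setting,
arXiv:2507.23645.

\bibitem{CVY} \auth{Chen R.M., Vasseur A.F., and Yu C.,}
Non-uniqueness for continuous solutions to 1D hyperbolic systems, arXiv:2407.02927.

\bibitem{Cheng} \auth{Cheng J.,}
Uniqueness and weak-BV stability in the large for isothermal gas dynamics, arXiv:2501.16244.

\bibitem{ChFK} \auth{Cheng J., Faile C., and Krupa S.G.,}
The unique limit of the Glimm--Lax construction for Sobolev data and obstructions to 1-d
convex integration, arXiv:2601.01349.

\bibitem{CR} \auth{Colombo R.M. and Risebro N.H.,}
Continuous dependence in the large for some equations of gas dynamics,
Comm. Partial Differential Equations 23 (1998), 1693--1718.

\bibitem{One}
Convex integration solutions to the $p$-system with one entropy, preprint, arXiv:2612.47080.

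\bibitem{Dafermos} \auth{Dafermos C.M.,}
{\sl Hyperbolic conservation laws in continuum physics,} 4th edition, Springer Verlag, 2016.

\bibitem{DiPerna1} \auth{DiPerna R.J.,}
Uniqueness of solutions to hyperbolic conservation laws,
Indiana Univ. Math. J. 28 (1979), 137--188.

\bibitem{DiPerna2} \auth{DiPerna R.J.,}
Convergence of the viscosity method for isentropic gas dynamics,
Commun. Math. Phys. 91 (1983), 1--30.

\bibitem{HW} \auth{Huang F.-M. and Wang Z.,}
Convergence of viscosity solutions for isothermal gas dynamics,
SIAM J. Math. Anal. 34 (2003), 595--610.

\bibitem{JS} \auth{Jia H. and \v Sver\'ak V.,}
Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy
space?, J. Funct. Anal. 268 (2015), 3734--3766.

\bibitem{KV} \auth{Kang M.-J. and Vasseur A.F.,}
Criteria on contractions for entropic discontinuities of systems of conservation laws,
Arch. Rational Mech. Anal. 222 (2016), 343--391.

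\bibitem{Krupa1} \auth{Krupa S.G.,}
Finite time stability for the Riemann problem with extremal shocks for a large class of
hyperbolic systems, J. Differential Equations 273 (2021), 122--171.

\bibitem{Krupa2} \auth{Krupa S.G.,}
The computational ansatz for convex integration of hyperbolic systems and a resolution of the
Strong Trace Conjecture, arXiv:2609.09353.

\bibitem{LS} \auth{LeFloch P.G. and Shelukhin V.,}
Symmetries and global solvability of the isothermal gas dynamics equations,
Arch. Rational Mech. Anal. 175 (2005), 389--430; arXiv:math/0701100.

\bibitem{LV} \auth{Leger N. and Vasseur A.F.,}
Relative entropy and the stability of shocks and contact discontinuities for systems of
conservation laws with non-BV perturbations, Arch. Rational Mech. Anal. 201 (2011), 271--302.

\bibitem{Nishida} \auth{Nishida T.,}
Global solution for an initial boundary value problem of a quasilinear hyperbolic system,
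Proc. Japan Acad. 44 (1968), 642--646.

\bibitem{Tartar} \auth{Tartar L.,}
Compensated compactness and applications to partial differential equations,
Res. Notes in Math. 39, Pitman, 1979, pp.~136--212.

\bibitem{Vishik} \auth{Vishik M.,}
Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal
incompressible fluid, Parts I and II, arXiv:1805.09426 and arXiv:1805.09440.

\bibitem{Wagner} \auth{Wagner D.H.,}
Equivalence of the Euler and Lagrangian equations of gas dynamics for weak solutions,
J. Differential Equations 68 (1987), 118--136.

\bibitem{Wazewski} \auth{Wa\.zewski T.,}
Sur un principe topologique de l'examen de l'allure asymptotique des int\'egrales des
\'equations diff\'erentielles ordinaires, Ann. Soc. Polon. Math. 20 (1947), 279--313.

\end{thebibliography}
\end{document}
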